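\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand\ip[2]{\langle{#1},{#2}\rangle}
\newcommand\BR{\mathbb{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\dd{{\mathrm d}}
\newcommand\ld{\lambda}
\newcommand\vep{\varepsilon}
\newcommand\bx{\mathbf{x}}
\newcommand\CB{\mathcal{B}}
\newcommand\CE{\mathcal{E}}
\newcommand\CK{\mathcal{K}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The Optimal Lipschitz Bound for Graphs over $\BR^4$]{The Optimal Lipschitz Bound in the Bernstein Problem\\ for Minimal and Calibrated Graphs over $\BR^4$}
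\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 53A10, Secondary 53C38, 49Q05, 35J60}

\begin{abstract}
We prove that an entire minimal graph over $\BR^4$, of any codimension, is affine if its Lipschitz constant is less than $\sqrt5$. The constant is optimal, and the Lawson--Osserman cone is the only extremal cone. For coassociative and Cayley graphs, we classify the borderline case and show that the smooth ones remain affine slightly beyond it.
\end{abstract}
\maketitle

\section{Introduction}

The Bernstein problem asks when an entire minimal graph of $f:\BR^n\to\BR^m$ has to be affine. A gradient bound suffices when $m=1$, and also when $n\le3$ by Barbosa \cite{B79} and Fischer-Colbrie \cite{FC80}. It does not suffice when $n=4$. Lawson and Osserman \cite{LO77} found that the graph of
\begin{align}\label{LO}
f(z,w)=\frac{\sqrt5}{2}\,\frac{(|z|^2-|w|^2,\,2z\bar w)}{\sqrt{|z|^2+|w|^2}}~,\qquad (z,w)\in\BC^2~,
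\end{align}
is a minimal cone. It is coassociative \cite{HL82}, and the singular values of $\dd f$ are $\sqrt5,\sqrt5,\sqrt5/2,0$. Any composition of \eqref{LO} with linear isometries $\BR^4\to\BR^4$ and $\BR^3\to\BR^m$ will be called a \emph{Lawson--Osserman map}.

The known conditions for flatness, in terms of the singular values $\ld_i$, stop short of this example.
\begin{itemize}
\item Wang \cite{W03} treated bounded gradient with $|\ld_i\ld_j|\le1-\vep$ for $i\ne j$. For $n\le7$, Ding, Jost and Xin \cite{DJX} allow $|\ld_i\ld_j|\le\sqrt2-\vep$.
\item Jost, Xin and Yang \cite{JXY18} treated $\prod_i\sqrt{1+\ld_i^2}\le3$.
\item Lien and Tsai \cite{LT} studied coassociative and Cayley graphs. Here the $\ld_i$ carry signs, and their elementary symmetric polynomials obey $\sigma_1=\sigma_3$. They proved flatness for coassociative graphs with $-2\sqrt2+\vep\le\sigma_2\le0$, for coassociative graphs with $1<\ld_i\ld_j\le\tau-\vep$, where $\tau$ is an explicit number in $(4,\frac92)$, and for Cayley graphs with $-\sqrt6+\vep\le\sigma_2\le0$. They also asked for a Bernstein theorem on the remaining Cayley component, $\sigma_2\ge6$.
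\end{itemize}

\subsection{The Main Results}
We call a Lipschitz map \emph{minimal} if its graph is a stationary varifold. The first theorem requires no calibration.

\begin{thma}[Theorem \ref{thm_min}]
Let $f:\BR^4\to\BR^m$ be a minimal map. If $\Lip f<\sqrt5$, then $f$ is affine. If $\Lip f=\sqrt5$, then either $f$ is affine or each blow-down of $f$ is a Lawson--Osserman map.
\end{thma}

The constant cannot be improved, even among real analytic maps (Remark \ref{rmk_sharp}). The general results above give the constant $2^{1/4}$. For calibrated graphs, more is true.

\begin{thmb}[Theorem \ref{thm_cal}]
Let $f$ be a minimal map on $\BR^4$ which satisfies one of the following at all its regular points:
\begin{enumerate}
\item its graph is coassociative or Cayley, and $|\ld_i|\le\sqrt5$ for all $i$;
\item its graph is coassociative, and $|\ld_i|\ge\sqrt5/2$ for $i=1,2,3$.
\end{enumerate}
Then $f$ is affine or a translate of a Lawson--Osserman map. Moreover, there is $\vep>0$ such that every smooth $f$ satisfying \textnormal{(1)} with $\sqrt5+\vep$, or \textnormal{(2)} with $\sqrt5/2-\vep$, is affine.
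\end{thmb}

Let us compare Theorem B with \cite{LT}. Since $\ld_3=(\ld_1+\ld_2)/(\ld_1\ld_2-1)$ on a coassociative graph, condition (2) holds whenever $1<\ld_i\ld_j\le5$. Thus $\tau$ is replaced by $5$, the value attained by \eqref{LO}. Condition (1) covers a neighborhood of $(1,1,1,1)$ in the component $\sigma_2\ge6$, which answers the question of \cite{LT}. On the components through the origin, it reaches $\sigma_2=-5$ at $(\sqrt5,-\sqrt5,0)$ and $\sigma_2=-10$ at $(\sqrt5,\sqrt5,-\sqrt5,-\sqrt5)$. On these two components the regions of \cite{LT} are not entirely contained in ours, as they include points such as $(\frac{12}5,-\frac23,-\frac23)$. We do not decide whether every smooth entire Cayley graph with bounded gradient is affine.

As in \cite{FC80,W03,LT}, we blow down to a cone and use a Bochner formula. The new step is to add to that formula a sharp inequality of Cordes type \cite{C56} on $S^3$, with a weight chosen so that \eqref{LO} gives equality.

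Section \ref{sec_pre} recalls the blow-down procedure. Section \ref{sec_int} derives the two integral formulae, and Section \ref{sec_LA} shows that their sum has a non-negative integrand. Theorem A is proved in Section \ref{sec_min} and Theorem B in Section \ref{sec_cal}. Some elementary inequalities are postponed to Appendix \ref{sec_claim}.

\section{Basic Properties of Lipschitz Minimal Graphs}\label{sec_pre}

We use the following standard consequences of the monotonicity formula, Allard's theorem \cite{A72} and the three-dimensional Bernstein theorem; see \cite{FC80} and \cite[Section 3]{D23}. Homogeneous maps are homogeneous of degree one.
\begin{itemize}
\item Minimal maps with $f_k(0)=0$ and bounded Lipschitz constants subconverge to a minimal map. The graphs converge as varifolds of multiplicity one, and the convergence is smooth wherever the limit is smooth.
\item Blow-ups and blow-downs are homogeneous. A point is regular if a blow-up there is linear, and $f$ is affine if a blow-down is linear. The density of a non-linear homogeneous minimal map at the origin is at least $1+\vep_0$, where $\vep_0=\vep_0(m)>0$.
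\item A homogeneous minimal map on $\BR^4$ is real analytic on $\BR^4\setminus\{0\}$.
\end{itemize}
Write $g=I+(\dd f)^T\dd f$ and $v=\sqrt{\det g}$. At regular points, the Laplacian of the graph is $\Delta_g=g^{ij}\partial_i\partial_j$, and $\Delta_gf=0$.

\section{Two Integral Formulae for Cones}\label{sec_int}

In this section and the next, $f:\BR^4\to\BR^m$ is homogeneous and minimal, and $\Delta$ is the Euclidean Laplacian.

\begin{lem}\label{lem_Cordes}
We have $\int_{S^3}|D^2f|^2\le\frac75\int_{S^3}|\Delta f|^2$. Equality holds only if $f|_{S^3}$ is a sum of spherical harmonics of degrees $1$ and $2$.
\end{lem}
\begin{proof}
Along $S^3$, $D^2f$ vanishes in the radial direction and equals $\nabla^2f+f\,g_{S^3}$ in the tangential ones. By the Bochner formula on $S^3$, both integrals are diagonal in spherical harmonics. On the eigenspace with eigenvalue $\ell\in\{0,3,8,15,\dots\}$, they multiply the squared $L^2$ norm by $(\ell-1)(\ell-3)$ and $(\ell-3)^2$, respectively. Finally, $\frac75(\ell-3)^2-(\ell-1)(\ell-3)=\frac25(\ell-3)(\ell-8)$.
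\end{proof}

At $\bx\in S^3$, choose an orthonormal basis $e_0,e_1,e_2$ of $\bx^\perp$ such that
\[
\ip{g^{-1}e_i}{e_j}=\delta_{ij}/K_i~,\qquad 1\le K_0\le K_1\le K_2~.
\]
Define the following vectors in $\BR^m$:
\[
h_{jk}=\frac{D^2f(e_j,e_k)}{\sqrt{K_jK_k}}~,\qquad u_i=\sqrt{K_i}\,\dd f(g^{-1}e_i)~,\qquad t_i=\sqrt{K_i}\,\dd f(e_i)~.
\]
Since $D^2f(\bx,\cdot)=0$, the equation $\Delta_gf=0$ reads $\sum_jh_{jj}=0$. For a triple $u=(u_0,u_1,u_2)$, let $u[h]$ be the tensor $\ip{u_i}{h_{jk}}$. Introduce the symmetric bilinear form
\[
\CK(V,V')=\sum_{i,j,k}\big(2V_{ijk}V'_{jik}+V_{iik}V'_{jjk}\big)~,\qquad \CK(V)=\CK(V,V)~.
\]

\begin{lem}\label{lem_Bochner}
Let $\CB=\sum_{j,k}K_j|h_{jk}|^2+\CK(u[h],t[h])$. Then $\int_{S^3}K_0K_1K_2\,\CB=0$.
\end{lem}
\begin{proof}
Let $F=\frac12|\dd f|^2$. Differentiating $g^{il}f_{il}=0$ gives $\Delta_gf_j=2g^{ip}g^{kl}\ip{f_p}{f_{jk}}f_{il}$. Also, $\partial_k\log v=g^{ip}\ip{f_p}{f_{ik}}$. Hence $v^{-1}\operatorname{div}_g(v\nabla F)$ equals
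\[
g^{kl}\Big[\ip{f_{jk}}{f_{jl}}+2g^{ip}\ip{f_p}{f_{jk}}\ip{f_j}{f_{il}}+g^{ip}\ip{f_p}{f_{ik}}\ip{f_j}{f_{jl}}\Big]~.
\]
The indices $i,j,k,l$ all occur in second derivatives, so they may be restricted to $\bx^\perp$. On $S^3$, the expression is therefore $\CB$.

Integrate $\operatorname{div}_g(v\nabla F)$ over the part of the cone where $1\le|\bx|^2+|f|^2\le4$. The conormal is radial and $F$ is constant along rays, so the integral vanishes. By homogeneity, it equals $\frac32\int_{S^3}v^2(1+|f|^2)^{-1}\CB$. Since $1+|f|^2=g(\bx,\bx)$, Cramer's rule gives $v^2/(1+|f|^2)=K_0K_1K_2$.
\end{proof}

\section{Some Linear Algebra}\label{sec_LA}

\begin{prop}\label{prop_key}
Suppose that $\Lip f\le\sqrt5$. Then at each point of $S^3$,
\[
\CE:=\CB+\frac9{K_0K_1K_2}\Big(|D^2f|^2-\frac75|\Delta f|^2\Big)\ge0~.
\]
The inequality is strict unless $h=0$ or $(K_0,K_1,K_2)=(1,6,6)$.
\end{prop}

The proof occupies this section. The hypothesis means $I\le g\le6I$, so $K_2\le6$. In formulae involving three indices, $\{i,j,k\}=\{0,1,2\}$.

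\subsection{The Quadratic Forms}
Put $p_i=(6u_i+t_i)/\sqrt{24}$ and $n_i=(6u_i-t_i)/\sqrt{24}$. Write $h_{00}=-2s$, $h_{11}=s+d$ and $h_{22}=s-d$. Then
\begin{align}\label{E_split}
\CE=A|s|^2-2B\ip sd+C|d|^2+\sum_iG_i|h_{jk}|^2+\CK(p[h])-\CK(n[h])~,
\end{align}
where $G_i=18/K_i+K_j+K_k$ and, with $(x,y,z)=(K_0,K_1,K_2)$,
\begin{align}\label{ABC}\begin{split}
A&=4x+y+z+50.4\Big(\frac1y+\frac1z\Big)-\frac{3.6}x\Big(7+\frac yz+\frac zy\Big)-\frac{14.4x}{yz}~,\\
B&=(z-y)\Big(1+\frac{3.6(7x-y-z)}{xyz}\Big)~,\qquad C=y+z+\frac{3.6}x\Big(7-\frac yz-\frac zy\Big)~.
\end{split}\end{align}

Let $V$ be symmetric and trace-free in its last two indices. Define $s_i,d_i$ by $V_{i11}=s_i+d_i$ and $V_{i22}=s_i-d_i$, and set $w_{ij}=V_{jij}$, $r_i=V_{ijk}$. Collecting terms gives
\begin{align}\label{K_split}\begin{split}
\CK(V)&=\CK_0+\CK_1+\CK_2+4(r_0r_1+r_1r_2+r_2r_0)~,\\
\CK_i&=12s_i^2+4(d_i^2+w_{ij}^2+w_{ik}^2)-(V_{ijj}-V_{ikk}-w_{ij}+w_{ik})^2~.
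\end{split}\end{align}
Up to sign, $V_{ijj}-V_{ikk}$ is $2d_0$, $3s_1-d_1$, $3s_2+d_2$ for $i=0,1,2$.

\subsection{Separating the Three Directions}
Let $\mu_i=\mu(K_i)$ and $\nu_i=\nu(K_i)$, where
\[
\mu(K)=\tfrac34(K+1-2/K)~,\qquad\nu(K)=\tfrac14(7-K-6/K)~.
\]
On $[1,6]$ we have $\mu-\nu=K-1$, $0\le4\nu<2.11$ and $4\mu\le\min\{3K+2,\frac72K\}$.

\begin{lem}\label{lem_sep}
\textnormal{(i)} For any $s\in\BR^m$, $\ip{n_1}s^2+\ip{n_2}s^2\le0.0876\,(6-K_1)|s|^2$.

\textnormal{(ii)} There are vectors $\hat p_i,\hat n_i\in\BR^2$ with $|\hat p_i|^2=\mu_i$ and $|\hat n_i|^2=\nu_i$, and linear maps $\pi_i:\BR^m\to\BR^2$, such that for all $c\in\BR^m$,
\[
\ip{p_i}c=\ip{\hat p_i}{\pi_ic}~,\qquad\ip{n_i}c=\ip{\hat n_i}{\pi_ic}~,\qquad\textstyle\sum_i|\pi_ic|^2\le|c|^2~.
\]
\end{lem}
\begin{proof}
The eigenvalues $a$ of $g^{-1}$ lie in $[\frac16,1]$, and $(\dd f)^T\dd f=g-I$. On this interval, $(6a-1)^2(a^{-1}-1)\le(7-2\sqrt6)(6a-1)$. Therefore
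\[
\Big|\sum_i\xi_in_i\Big|^2\le\frac{7-2\sqrt6}{24}\sum_i(6-K_i)\xi_i^2~,
\]
which implies (i).

Next, $a^{-1}-1\le6(1-a)$, and $|g^{-1}\xi|$ is at least the length of its projection to $\bx^\perp$. It follows that
\[
\Big|\sum_i\xi_iu_i+\zeta_it_i\Big|^2\le\sum_i(K_i-1)\Big(\frac{\xi_i^2}{K_i}+2\xi_i\zeta_i+6\zeta_i^2\Big)~.
\]
Each summand is positive semi-definite, so it equals $|\xi_i\hat u_i+\zeta_i\hat t_i|^2$ for some $\hat u_i,\hat t_i$ in the $i$-th copy of $\BR^2$. Thus $\hat u_i\mapsto u_i$, $\hat t_i\mapsto t_i$ extends to a linear contraction $(\BR^2)^3\to\BR^m$. Let $(\pi_0,\pi_1,\pi_2)$ be its adjoint, and take $\hat p_i,\hat n_i=(6\hat u_i\pm\hat t_i)/\sqrt{24}$.
\end{proof}

If $\mu_i=0$ or $\nu_i=0$, then $p_i=0$ or $n_i=0$, respectively. The terms with that denominator are then omitted.

\subsection{The Proof of Proposition \ref{prop_key}}
The following is verified in Appendix \ref{sec_claim}.

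\begin{claim}\label{claim}
Suppose that $(K_0,K_1,K_2)\ne(1,6,6)$. There are numbers $\alpha>12\nu_0$, $\beta\ge2K_0+3$, $\omega>0$ and $(\kappa,\kappa_0)\in\{(2.11,0),(5,1)\}$ with $\beta>\kappa$, such that the following hold for $\{i,j\}=\{1,2\}$.
\begin{enumerate}
\item[(a)] $As^2-2Bsd+Cd^2\ge\big(\alpha+0.0876\,\omega(6-K_1)\big)s^2+\beta d^2$ for all $s,d\in\BR$.
\item[(b)] $\CK_i\le\omega s_i^2+\kappa\,d_i^2/\nu_i+\kappa\,w_{ij}^2/\nu_j+(4\nu_0+\kappa_0)\,w_{i0}^2/\nu_0$ for $V=n[h]$.
\item[(c)] $\dfrac{4\mu_i}{\beta-\kappa+4\mu_i}+\dfrac{4\mu_j}{G_0-\kappa+4\mu_j}+\dfrac{4\mu_0}{G_j-\kappa_0+4K_0-4}<1+\dfrac{3\alpha}{\alpha+12\mu_i}$.
\item[(d)] $\sum_l(G_l-4\nu_l)X_l^2+4\sum_{l<l'}\sqrt{\mu_l\mu_{l'}}\,X_lX_{l'}$ is positive definite on $\BR^3$.
\end{enumerate}
\end{claim}

Let $q(h)=\alpha|s|^2+\beta|d|^2+\sum G_i|h_{jk}|^2$. By (a) and Lemma \ref{lem_sep}(i),
\[
\CE\ge q(h)+\CK(p[h])-\big[\CK(n[h])-\omega\ip{n_1}s^2-\omega\ip{n_2}s^2\big]~.
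\]
By Lemma \ref{lem_sep}(ii), $q(h)\ge\sum_iq(\pi_ih)$. The right hand side is a sum of fifteen terms $\Gamma|\pi_ic|^2$, with $c\in\{s,d,h_{01},h_{02},h_{12}\}$. For $0\le\Gamma'\le\Gamma$,
\[
\Gamma|\pi_ic|^2\ge\Gamma'\ip{n_i}c^2/\nu_i+(\Gamma-\Gamma')\ip{p_i}c^2/\mu_i~.
\]
We choose $\Gamma'$ so that the first terms absorb the bracket above. To do so, bound $\CK_1$ and $\CK_2$ by (b), bound $\CK_0$ by dropping the last square in \eqref{K_split}, and use $4\sum r_ir_j\le4\sum r_i^2$. What remains splits into four blocks in the entries of $V=p[h]$.

For $\{i,j\}=\{1,2\}$, the block of $\CK_i$ is
\[
\frac\alpha{\mu_i}s_i^2+\frac{\beta-\kappa}{\mu_i}d_i^2+\frac{G_0-\kappa}{\mu_j}w_{ij}^2+\frac{G_j-4\nu_0-\kappa_0}{\mu_0}w_{i0}^2+\CK_i~.
\]
By \eqref{K_split}, this is a positive diagonal form minus $(3s_i\pm d_i\pm w_{ij}\pm w_{i0})^2$. The Cauchy--Schwarz criterion for its positivity is exactly (c).

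The block of $\CK_0$ is
\[
\frac{\alpha-12\nu_0}{\mu_0}s_0^2+\frac{\beta-4\nu_0}{\mu_0}d_0^2+\frac{G_2-4\nu_1}{\mu_1}w_{01}^2+\frac{G_1-4\nu_2}{\mu_2}w_{02}^2+\CK_0~.
\]
Since $G_{3-j}\ge4+K_j$ for $j=1,2$, the same criterion follows from
\[
\frac{4\mu_0}{\beta+4K_0-4}+\sum_{j=1}^2\frac{\mu_j}{G_{3-j}+4K_j-4}\le\frac{4\mu_0}{6K_0-1}+\sum_{j=1}^2\frac{\mu_j}{5K_j}\le\frac35+\frac7{20}<1~.
\]

The block of the $r_l$ is the form in (d), with $r_l=\sqrt{\mu_l}X_l$.

All these conditions are strict, so they persist when $q$ is replaced by $(1-\vep)q$ for small $\vep>0$. Hence $\CE\ge\vep q(h)$, which is positive unless $h=0$.

If $(K_0,K_1,K_2)=(1,6,6)$, then $n=0$, $p_0=0$, $A=B=0$, $C=G_0=30$ and $G_1=G_2=10$. The same argument applies with $\alpha=0$, $\beta=30$ and $\Gamma'=0$, and all four blocks are non-negative. \qed

\section{Bernstein Theorem for Minimal Graphs}\label{sec_min}

\begin{thm}\label{thm_min}
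A homogeneous minimal map $f:\BR^4\to\BR^m$ with $\Lip f\le\sqrt5$ is linear or a Lawson--Osserman map. Consequently, Theorem A holds.
\end{thm}
\begin{proof}
\textit{Step 1: the singular values}. Lemmas \ref{lem_Cordes} and \ref{lem_Bochner} give $\int_{S^3}K_0K_1K_2\,\CE\le0$. By Proposition \ref{prop_key}, $\CE\equiv0$, and equality holds in Lemma \ref{lem_Cordes}. Suppose that $f$ is not linear. By analyticity, $h\ne0$ on a dense set, so $(K_0,K_1,K_2)\equiv(1,6,6)$.

Since $I\le g\le6I$, each $e_i$ is then an eigenvector of $g$, and so is $\bx$. Thus $\ip f{\dd f(e_i)}=g(\bx,e_i)=0$, and $|f|=k|\bx|$ for a constant $k$. Differentiating twice gives $\ip f{D^2f(e_i,e_i)}=k^2-(K_i-1)$ on $S^3$. The equation $\Delta_gf=0$ now yields $k^2+\frac13(k^2-5)=0$, that is, $k^2=\frac54$.

It follows that $|\nabla f|^2=10=8|f|^2$ on $S^3$, so the harmonic of degree $1$ is absent. Hence $f=kQ/|\bx|$, where $Q$ is a harmonic quadratic map with $|Q|=|\bx|^2$.

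\textit{Step 2: identifying $Q$}. Fix $\bx\in S^3$ and a unit vector $e\in\operatorname{span}(e_1,e_2)$. Write $Q(\bx\cos\theta+e\sin\theta)=c+a\cos2\theta+a'\sin2\theta$. This has length $1$ for all $\theta$, and $|a'|=\frac12|\dd Q(e)|=1$. Therefore $c=0$, and $Q(e)=-Q(\bx)$. Harmonicity gives $Q(e_0)=Q(\bx)$, and we also have $\dd Q_\bx(e_0)=0$.

In complex coordinates $z$ on $\operatorname{span}(\bx,e_0)$ and $w$ on $\operatorname{span}(e_1,e_2)$, we obtain
\[
Q=(|z|^2-|w|^2)\,Q(\bx)+2L_1(zw)+2L_2(z\bar w)
\]
for real linear maps $L_1,L_2$. The identity $|Q|=|z|^2+|w|^2$ forces $L_1$ and $L_2$ to be conformal, with images orthogonal to each other and to $Q(\bx)$. If both were non-zero, $\dd Q$ would have rank $4$ somewhere, contrary to $K_0\equiv1$. So $f$ is a Lawson--Osserman map.

Theorem A follows by applying this to the blow-downs.
\end{proof}

\begin{rmk}\label{rmk_sharp}
Let $H:S^3\to S^2$ be the Hopf map. Ding and Yuan \cite{DY06} constructed non-affine analytic minimal maps $\rho(r)H(\bx/r)$ on $\BR^4$, where $r=|\bx|$, $0\le\rho\le\frac{\sqrt5}2r$, $\rho'\ge0$ and $\rho'(0)=0$. With $\varphi=\rho/r$, the equation is
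\[
\frac{r\rho''}{1+(\rho')^2}=\frac{8\varphi-(3+4\varphi^2)\rho'}{1+4\varphi^2}~.
\]
Hence $\rho'\le\max_\varphi8\varphi/(3+4\varphi^2)=2/\sqrt3$. The singular values are $2\varphi,2\varphi,\rho',0$, so the Lipschitz constant is at most $\sqrt5$. Theorem A is thus sharp for analytic maps.
\end{rmk}

\section{Bernstein Theorems for Coassociative and Cayley Graphs}\label{sec_cal}

We follow the conventions of \cite{LT}, with coordinates $x^i$ on the domain and $y^i$ on the target. A coassociative graph is a Cayley graph contained in $\{y^0=0\}$. The following facts are taken from \cite[Lemmas 2.1, 2.3, 3.1 and 4.1]{LT}.

Let $I_1,I_2,I_3$ be the complex structures of $\dd x^{0i}+\dd x^{jk}$ on the domain and of $\dd y^{0i}+\dd y^{jk}$ on the target. A linear map with Cayley graph becomes $\operatorname{diag}(\ld_0,\dots,\ld_3)$, with $\sigma_1=\sigma_3$, after orthogonal coordinate changes that rotate the two triples in the same way. Moreover, $\sigma_2\notin(0,6)$. In the coassociative case one can take $\ld_0=0$. If in addition $|\ld_1|,|\ld_2|,|\ld_3|>1$, one can take $\ld_i=\tan\theta_i$ with $\theta_i\in(0,\frac\pi2)$ and $\theta_1+\theta_2+\theta_3=\pi$.

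\subsection{Coassociative Cones}

\begin{prop}\label{prop_coass}
A homogeneous minimal map with coassociative graph and $|\ld_i|\ge\sqrt5/2$ for $i=1,2,3$ is linear or a Lawson--Osserman map.
\end{prop}
\begin{proof}
Let $\theta_3$ be the least angle, and write $c_i=\cos\theta_i$, $s_i=\sin\theta_i$. Then $c_3\le\frac23$. In this proof we use the frame
\[
e_0=-\partial_{x^0}~,\qquad e_i=c_i\partial_{x^i}+s_i\partial_{y^i}~,\qquad n_i=c_i\partial_{y^i}-s_i\partial_{x^i}~,
\]
and the second fundamental form $h_{ijk}=\ip{D_{e_j}e_k}{n_i}$. By \cite[Corollary 3.3 and Lemma 5.1]{LT},
\begin{align}\label{coass_h}
\textstyle\sum_{i=1}^3h_{iik}=0~,\qquad h_{i0k}=h_{ljk}-h_{jlk}\quad\text{for cyclic }(i,j,l)~.
\end{align}

\textit{Step 1: a barrier}. The function $\phi=c_3^2$ is the largest eigenvalue of $Q_{ij}=\ip{\partial_{y^i}^\perp}{\partial_{y^j}^\perp}$. At a given point, differentiation and the Bochner formula for $y^3$ give
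\[
e_k(Q_{ij})=-c_is_jh_{ijk}-c_js_ih_{jik}~,\qquad\tfrac12\Delta_gQ_{33}=s_3^2\sum_{i,k}h_{i3k}^2-c_3^2\sum_{j,k}h_{3jk}^2~.
\]
Let $U$ be a unit field in $\BR^3$ which, at this point, equals $\partial_{y^3}$ and has $\nabla U^j=\rho_j\nabla Q_{3j}$ for $j=1,2$. Here $\rho_j\ge0$ and $\rho_j(c_3^2-c_j^2)\le1$. Then $\tilde\phi=Q(U,U)$ touches $\phi$ from below, and
\[
\tfrac12\Delta_g\tilde\phi\ge\tfrac12\Delta_gQ_{33}+\textstyle\sum_j\rho_j|\nabla Q_{3j}|^2~.
\]
For $j=1,2$, the variables $X=h_{3jk}$ and $Y=h_{j3k}$ contribute $s_3^2Y^2-c_3^2X^2+\rho_j(c_3s_jX+c_js_3Y)^2$. We can make this at least
\[
\tfrac12c_3s_3\big[\varsigma_j(X+Y)^2+\tau_j(X-Y)^2\big]~,
\]
where $(\varsigma_j,\tau_j)=(\cot(\theta_j-\theta_3),\cot\theta_{3-j})$ if $\cot(\theta_j-\theta_3)\le10$, and $(\varsigma_j,\tau_j)=(10,\frac12\cot\theta_{3-j})$ otherwise. Indeed, if $\theta_j>\theta_3$, the choice $\rho_j=(c_3^2-c_j^2)^{-1}$ gives the first expression exactly. If $\theta_j=\theta_3$, take $\rho_j$ large. The numbers $\varsigma_j,\tau_j$ range in a compact subset of $(0,\infty)$.

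Put $a_j=\frac12(\varsigma_j+\tau_j)$ and $b_j=\frac12(\varsigma_j-\tau_j)$. In the first case $1/a_j=(c_3^2-c_j^2)/(c_3s_3)<2/\sqrt5$, and in the second $1/a_j\le1/5$. Since $c_1^2+c_2^2\ge1-c_3$ and $3c_3^2+c_3\le2$, we get
\begin{align}\label{harm}
1/a_1+1/a_2\le\tan\theta_3~.
\end{align}
Equality requires $c_3=\frac23$ and $\theta_1=\theta_2$, that is, the singular values of \eqref{LO}.

\textit{Step 2: the quadratic form}. Let $\delta=|\nabla\tilde\phi|=2c_3s_3(\sum_kh_{33k}^2)^{1/2}$. Let $H=(h_{3jk})_{0\le j,k\le2}$, and $Y_{jk}=h_{j3k}$ for $j=1,2$. By \eqref{coass_h}, after changing these by $O(\delta)$ we may assume
\[
\tr H=0~,\quad Y_{11}=-Y_{22}~,\quad Y_{12}=Y_{21}~,\quad Y_{23}=-Y_{10}~,\quad Y_{13}=Y_{20}~.
\]
Then $\Delta_g\tilde\phi\ge2c_3s_3\,G-O(\delta|h|)$, where
\[
G=-\cot\theta_3\sum_{k\le2}H_{0k}^2+\sum_{j=1}^2\Big[\sum_{k\le2}(a_jH_{jk}^2+2b_jH_{jk}Y_{jk})+a_j\sum_{k\le3}Y_{jk}^2\Big]~.
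\]
By \eqref{harm} and Cauchy--Schwarz, $G\ge0$ when $Y=0$. It is then positive unless $H=0$ or \eqref{harm} is an equality.

For general $Y$, minimizing over $Y$ and using \eqref{harm} gives
\[
(a_1+a_2)G\ge\sum_{j=1}^2\varsigma_j\tau_j(H_{0j}^2+H_{jj}^2+H_{12}^2)+(\varsigma_1\tau_2+\varsigma_2\tau_1)(H_{12}^2-H_{11}H_{22})~.
\]
If $\det H=0$, then $|He_0|^2\le\frac12|H|^2$, which is equivalent to $H_{11}H_{22}\le H_{12}^2$. By compactness, there is $c>0$ such that $G\ge c|H|^2$ whenever $H$ has an eigenvalue of modulus at most $c|H|$.

Suppose that $H$ has no such eigenvalue. The unit radial vector $\xi=\xi'+\xi_3e_3$ lies in the kernel of $h$. This gives $|H\xi'|=O(\delta)$ and $|Y|=O(|\xi'||h|+\delta)$. Hence $|H||Y|=O(\delta|h|)$, and $G\ge-O(\delta|h|)$. In all cases, $\Delta_g\tilde\phi\ge-O(|h|)|\nabla\tilde\phi|$ at the given point.

\textit{Step 3: the maximum principle}. The function $\phi$ is constant along rays, so it attains its maximum. By Calabi's strong maximum principle for barriers \cite{C58}, it is constant. Then $\delta=0$ and $G\le0$ at every point.

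Wherever $H\ne0$, Step 2 forces $\xi'=0$, $Y=0$ and equality in \eqref{harm}. There $\theta_3$ is simple, so such points form an open set. If this set is non-empty, analyticity shows that $f$ has the singular values of \eqref{LO} everywhere, and Theorem \ref{thm_min} applies.

Otherwise $H\equiv0$, and $G\le0$ gives $Y\equiv0$. By \eqref{coass_h}, $h_{ijk}=h_{jik}$ for $i,j\ge1$. The formula $\Delta_g\log v=|h|^2+\sum\ld_i\ld_jh_{ijk}h_{jik}$ of \cite{FC80,W03} now gives $\Delta_g\log v\ge|h|^2$. So $f$ is linear by the maximum principle.
\end{proof}

\subsection{A Topological Obstruction and the Proof of Theorem B}

\begin{lem}\label{lem_deg}
No sequence of smooth maps $f_k:\BR^4\to\BR^4$ with Cayley graphs and bounded Lipschitz constants converges to a Lawson--Osserman map.
\end{lem}
\begin{proof}
Suppose that $f$ is such a limit. The convergence is smooth near $S^3$, so the graph of $f$ is Cayley. The relation $\sigma_1=\sigma_3$ forces its non-zero singular values to have the same sign, so $\sigma_2=10$.

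Let $\Pi(L)=L-\sum_iI_iLI_i$. This operation commutes with the coordinate changes above, and sends $\operatorname{diag}(\ld_i)$ to $\sigma_1I$. Thus $2\sigma_2=\frac14|\Pi(L)|^2-|L|^2$ is continuous in $L$. For large $k$, connectedness gives $\sigma_2(\dd f_k)\ge6$ on all of $\BR^4$. In particular, $\Pi(\dd f_k)$ is invertible everywhere.

Let $\mathbf n$ be a unit vector orthogonal to the image of $f$. The field $\Pi(\dd f_k)^T\mathbf n$ has no zero in $\BR^4$, so it has degree $0$ on $S^3$. It converges there to $\Pi(\dd f)^T\mathbf n$. By the diagonal form, this field spans $\ker\dd f$, which is tangent to the Hopf fibers. A nowhere vanishing tangent field of $S^3$ has degree $1$, a contradiction.
\end{proof}

\begin{thm}\label{thm_cal}
Theorem B holds.
\end{thm}
\begin{proof}
Conditions (1) and (2) both bound the Lipschitz constant. For (2), note that $|\ld_i|\ge1.1$ for all $i$ implies $|\ld_i|<11$. Both conditions pass to blow-ups and blow-downs.

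Suppose that $f$ is not affine. By Theorem \ref{thm_min} or Proposition \ref{prop_coass}, its blow-down is a Lawson--Osserman map. By Lemma \ref{lem_deg}, $f$ has a singular point. The blow-up at that point is again a Lawson--Osserman map. The densities at this point and at infinity therefore agree, and the monotonicity formula shows that the graph is a cone about this point. This proves the first assertion.

If the second assertion fails, there are smooth non-affine $f_k$ satisfying the relaxed condition with $\vep=1/k$. Their blow-downs have density at least $1+\vep_0$, so they subconverge to a non-linear homogeneous map satisfying (1) or (2). This limit is a Lawson--Osserman map. Suitable rescalings of the $f_k$ converge to it, contradicting Lemma \ref{lem_deg}.
\end{proof}

\appendix
\section{The Proof of Claim \ref{claim}}\label{sec_claim}

Throughout, $(x,y,z)=(K_0,K_1,K_2)\ne(1,6,6)$, $b=1-1/x$ and $\eta=6-y$.

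\textit{Step 1: reduction to $z=6$}. Since $y+z\le6+yz/6$, we have $B\ge0$ in \eqref{ABC}. For $0<\rho\le1$,
\begin{align}\label{AMGM}
As^2-2Bsd+Cd^2\ge(A-\rho B)s^2+(C-B/\rho)d^2~.
\end{align}
The coefficient $A-\rho B$ is non-increasing in $z$, because
\begin{align*}
-z^2\partial_zA&=(36-z^2)+14.4(1-x/y)+3.6(z^2-y^2)/(xy)\ge0~,\\
-z^2\partial_z(A-B)&=75.6-7.2y/x-14.4x/y>0~.
\end{align*}
At $z=6$, using $(x-1)/y\le b$,
\begin{align}\label{z6}\begin{split}
A&\ge\frac\eta3+\Big(\frac{11}{15}+0.6b\Big)\frac{\eta^2}y+30b+4(x-1)~,\\
B&=\eta\Big(0.4+\frac{0.6}y+0.6b+\frac{3.6b}y\Big)~.
\end{split}\end{align}
Define
\[
(\alpha_0,\gamma)=(24b,\,1)\ \text{ if }x\le\tfrac65~,\qquad(\alpha_0,\gamma)=\Big(4x+20-\frac{26}x,\ \frac{10}{5x+4}\Big)\ \text{ if }x>\tfrac65~.
\]
In both cases, $\alpha_0\ge12\nu_0=3(6-x)b$. Steps 2 and 3 establish (a) and (b) with $\alpha>\alpha_0$, together with
\begin{align}\label{prod}
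(\beta-\kappa)(G_0-\kappa)>16\gamma^2\mu_1\mu_2~.
\end{align}

\textit{Step 2: the case $x>\frac65$ or $y\le2$}. Take $\rho=1$, $\omega=12$ and $(\kappa,\kappa_0)=(2.11,0)$. Then (b) follows by dropping the last square in \eqref{K_split}. Set
\[
\alpha=\eta\Big(\frac{3.8}y-1.852-1.2b\Big)+30b+4(x-1)~,\qquad\beta=2y+3+18\Big(\frac1x-\frac1y\Big)~.
\]
By \eqref{z6}, $A-B\ge\alpha+0.0876\,\omega\eta$. The function $C-B$ is affine in $1/z$. Its values at $z=y$ and $z=6$ are $2y+18/x$ and $2y+3+(25.2-1.2y)(1/x-1/y)$, both at least $\beta$. This proves (a).

If $y\le2$, then $\alpha>24b$. In general, $\eta(3.8/y-c)\ge2\sqrt{22.8c}-3.8-6c$. This exceeds $-2$ at $c=1.852$ and $-6$ at $c=3.052$. Interpolating in $b$ gives $\alpha>-2+26b+4(x-1)=4x+20-26/x$. Hence $\alpha>\alpha_0$.

To obtain \eqref{prod}, we show that
\[
G_0-\kappa\ge0.99\gamma\cdot4\mu_2\qquad\text{and}\qquad\beta-\kappa\ge1.02\gamma\cdot4\mu_1~.
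\]
For the first, $4\mu_2\le3z+2$, and $(G_0-\kappa)/(3z+2)$ decreases in $z$. So this ratio is at least $(18/x+x+3.89)/20$, which exceeds $1$ for $x\le\frac65$. For larger $x$, use $5x^2\ge14x-9.8$ to get
\[
(18/x+x+3.89)(5x+4)\ge37.45x+72/x+95.76>198~.
\]
For the second, the difference of the two sides is concave in $y$, so it suffices to check $y=6$ and $y=x$. Both are immediate for $x\le\frac65$. For larger $x$, they follow from
\begin{gather*}
(9.89+18/x)(5x+4)=129.56+49.45x+72/x>204~,\\
10x^2-18.15x-27.04+61.2/x\ge17.85x+61.2/x-59.44>0~.
\end{gather*}

\textit{Step 3: the case $x\le\frac65$ and $y>2$}. Take $(\kappa,\kappa_0)=(5,1)$ and $\omega=3+9(0.112\eta+1.25b)$. By \eqref{K_split},
\[
\CK_i\le3s_i^2+6|s_i|(|d_i|+|w_{ij}|+|w_{i0}|)+4(d_i^2+w_{ij}^2+w_{i0}^2)~.
\]
Apply $6|sw|\le9\vartheta s^2+w^2/\vartheta$ to the three cross terms, with $\vartheta=\nu_i/(5-4\nu_i)$, $\nu_j/(5-4\nu_j)$ and $\nu_0$. We have $\nu_0\le1.25b$, and for $K>1$,
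\[
\frac{\nu(K)}{5-4\nu(K)}=\frac{6-K}{4\big(K-1+5/(K-1)\big)}\le0.056(6-K)~.
\]
This proves (b).

Take $\rho=\eta/5$. If $\eta=0$, then $B=0$ and $C\ge27$, and the conclusions below hold without \eqref{AMGM}. By \eqref{z6},
\begin{align*}
A-\rho B-0.0876\,\omega\eta&\ge\eta\Big[0.07+\eta\Big(\frac{0.613}y-0.169\Big)\Big]\\
&\quad+b\Big[34-0.12\eta^2\Big(1+\frac1y\Big)-0.99\eta\Big]~.
\end{align*}
Since $\eta(0.613/y-0.169)\ge-(\sqrt{1.014}-\sqrt{0.613})^2>-0.06$ and $\eta<4$, we may take $\alpha=0.01\eta+27b>\alpha_0$.

Next, up to terms independent of $z$, $\rho C-B=c_1z+c_2/z$, where
\[
c_1=\frac{y-1}5\Big(\frac{3.6}{xy}-1\Big)~,\qquad c_2=25.2-\frac{0.72y(11-y)}x>0~.
\]
If $c_1>0$, then $y<3.6$, and $36c_1<6<c_2$. So $C-B/\rho$ is least at $z=6$, where it equals
\[
y+1-\frac{21}y+\frac1x\Big(28.2-0.6y-\frac{3.6}y\Big)\ge y+21-\frac{21}y=:\beta~.
\]
This proves (a), and $\beta\ge12.5$.

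Finally, $G_0-5\ge10+y+z\ge(16+y)\cdot4\mu_2/20$, and
\[
(\beta-5)(16+y)-80\mu_1=y^2-28y+175-216/y~.
\]
The right hand side is concave on $[2,6]$, with endpoint values $15$ and $7$. This gives \eqref{prod}.

\textit{Step 4: the inequality \textnormal{(c)}}. For $X,Y\ge0$ with $XY<\gamma^{-2}$,
\[
\frac X{1+X}+\frac Y{1+Y}=1+\frac{XY-1}{(1+X)(1+Y)}<1+\frac{1-\gamma}{1+\gamma}~.
\]
By \eqref{prod}, this bounds the first two terms in (c). Since $G_j\ge3+x+K_i$ and $12\mu_i\le9K_i+6$, it remains to show
\begin{align}\label{last}
\frac{1-\gamma}{1+\gamma}+\frac{3b(x+2)}{K_i+5x-1-\kappa_0}\le\frac{3\alpha_0}{\alpha_0+9K_i+6}~.
\end{align}
Multiply by $\alpha_0+9K_i+6$. The left hand side then increases with $K_i$, because $\alpha_0+6\le9(5x-2)$. So we may take $K_i=6$.

If $x\le\frac65$, the left hand side of \eqref{last} is at most $b$, and the right hand side is $72b/(24b+60)\ge b$. If $x>\frac65$, then $\kappa_0=0$, and the right hand side minus the left hand side is
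\[
\frac{70x^5-384x^4+771x^3-41x^2+396x-1092}{5x(x+1)(5x+14)(2x^2+40x-13)}~.
\]
The numerator exceeds $34$ at $x=\frac65$. Its derivative is $x^2(350x^2-1536x+2313)+396-82x$, which is positive for $x\ge1$ because the quadratic factor exceeds $600$.

\textit{Step 5: the form in \textnormal{(d)}}. The form equals $\sum m_lX_l^2+2(\sum\sqrt{\mu_l}X_l)^2$, where
\[
m_l=e(K_l)-D~,\qquad e(K)=\frac{3(6-K)(K+3)}{2K}~,\qquad D=13-x-y-z~.
\]
Let $\zeta=6-z$. For $l\in\{0,1\}$, let $t=6-K_l\ge\zeta$. Then $D\le t+\zeta$, so
\[
m_l\ge\frac{K_l+9}{2K_l}\,t-\zeta\ge\frac t4~.
\]
If $t=0$, then $m_l=x-1>0$. Thus $m_0,m_1>0$, and the form is positive definite when $m_2\ge0$.

Suppose that $m_2<0$. Since $e(z)\ge2\zeta$, we have $x+y<7$ and $-m_2\le t-\zeta$. Hence $-m_2/m_l\le2K_l/(K_l+9)$, and
\[
\frac{-2\mu_lm_2}{m_l}\le K_l+\frac{2K_l^2-6K_l-6}{K_l+9}~.
\]
The last fraction is at most $2$ for $K_1\le6$, and negative for $K_0<\frac72$. Therefore
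\[
-2m_2\Big(\frac{\mu_0}{m_0}+\frac{\mu_1}{m_1}\Big)\le x+y+2<x+y+z+\frac{24}z-7=m_2+2\mu_2~.
\]
This says that the determinant $m_0m_1m_2(1+\sum2\mu_l/m_l)$ is positive. The form has at least two positive eigenvalues, so it is positive definite. \qed

\end{document}
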